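\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}
\title[Intermediate Factor theorem for $C^*$-simple groups]{Intermediate Factor theorem for $C^*$-simple Groups and Boundaries of Product Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
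\subjclass[2020]{Primary 37B05, 46L55; Secondary 46L06, 37B10}
\keywords{Intermediate Factor theorem, Splitting of tensor products, Furstenberg boundary, $C^*$-simple groups}

\begin{abstract}
Let $G$ be a nontrivial countable $C^*$-simple group and let $\cA$ be a separable $G$-simple unital $C^*$-algebra. We construct continuum many free metrizable $G$-boundaries whose product $X$ is a boundary, and such that the invariant $C^*$-algebras between $\cA$ and $\cA\otimes_{\min}C(X)$ are exactly those coming from subproducts. Thus a topological Intermediate Factor theorem holds for every $C^*$-simple group, and every such group has a free boundary with no nontrivial proper factor. We show that $C^*$-simplicity is necessary. As an application, we prove that $\Gamma_1\times\Gamma_2$ has a nontrivial boundary on which both factors act minimally if and only if each factor has a nontrivial $C^*$-simple quotient. Such a boundary is disjoint from $\partial_F\Gamma_1\times\partial_F\Gamma_2$. Hence the Bader--Shalom factor theorem has no topological analogue for $\partial_F(\Gamma_1\times\Gamma_2)$, even up to Gleason covers.
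\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

When is a $C^*$-algebra lying between $\cA$ and $\cA\otimes_{\min}\mathcal B$ itself a tensor product? For simple $\cA$, the splitting theorems of Zacharias \cite{Zac} and Zsid\'o \cite{Zsi} address this, following Ge--Kadison \cite{GK}. When a group acts and the algebras are commutative, one is asking for all factors between $Y\times X$ and $Y$. An answer in the case where $X$ is a boundary is called an Intermediate Factor theorem (IFT).

The known topological results of this kind use special features of the group. Dani \cite{Dani} showed that the continuous factors of the action of a higher rank lattice on the full flag manifold are the partial flag manifolds. They are therefore indexed by the subsets of the set of simple roots. Shah \cite{Shah} proved a relative version over homogeneous spaces. Amrutam and Jiang \cite[Theorem~1.1]{AJ} proved an IFT for $\Gamma_1\times\Gamma_2$ acting on a product of boundaries, in analogy with the measurable theorem of Bader--Shalom \cite{BS}. More recently, Houdayer and Le Bars \cite{HLB} obtained a crossed product version of Dani's theorem for lattices in products of rank one groups. In another direction, Suzuki \cite{Suz} found prime Cantor systems for infinite free products. Disjointness of $X$ and $Y$ alone does not force splitting, as Glasner and Weiss \cite{GW} showed.

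This leaves two questions. Which groups have a boundary satisfying an IFT? Does the theorem for product groups extend, in some form, to the Furstenberg boundary of the product? Our main result answers the first, and we use it to answer the second.

\begin{thm}\label{thm:main}
Let $G$ be a nontrivial countable $C^*$-simple group. Let $\cA$ be a separable $G$-simple unital $C^*$-algebra, and let $\mathcal H$ be a countable family of infinite subgroups of $G$. Put $\bT=\{0,1\}^{\mathbb N}$. There are free metrizable $G$-boundaries $X_t$, $t\in\bT$, such that the following hold, where $X_T=\prod_{t\in T}X_t$ and $X=X_{\bT}$.
\begin{enumerate}
\item $X$ is a $G$-boundary, every $H\in\mathcal H$ acts minimally on $X$, and $\cA\otimes_{\min}C(X)$ is $G$-simple.
\item Every $G$-invariant $C^*$-algebra $\cC$ with
\[\cA\subset\cC\subset\cA\otimes_{\min}C(X)\]
equals $\cA\otimes_{\min}C(X_T)$ for a unique subset $T\subset\bT$.
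\item If $G$ is exact, then every action $G\curvearrowright X_t$ is amenable.
\end{enumerate}
\end{thm}

Keeping $n$ of the coordinates, we get the same lattice of factors as in Dani's theorem in rank $n$. No geometry is assumed: $G$ may be a torsion group, or fail to be exact. Nor does $\cA$ need property (S). The case of a single coordinate is worth recording. A $G$-space is \emph{prime} if its only factors are itself and the point.

\begin{cor}\label{cor:prime}
Every nontrivial countable $C^*$-simple group $G$ has a free, metrizable, prime boundary $X$. Given a metrizable minimal $G$-space $Y$, we can arrange that $Y\times X$ is minimal and that no factor lies strictly between $Y\times X$ and $Y$.
\end{cor}

We turn to the second question. For a product measure, Bader and Shalom show that \emph{every} factor of the Poisson boundary of $\Gamma_1\times\Gamma_2$ is a product. As pointed out in \cite{AJ}, the natural topological counterpart of the Poisson boundary here is $\partial_F(\Gamma_1\times\Gamma_2)$. By \cite[Proposition~4.8]{AJ}, it differs from $\partial_F\Gamma_1\times\partial_F\Gamma_2$ for nonamenable factors, because the latter space is not extremally disconnected. That argument leaves open the possibility that $\partial_F(\Gamma_1\times\Gamma_2)$ is just the Gleason cover of the product. We show that it can be far larger.

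\begin{thm}\label{thm:product}
Let $G=\Gamma_1\times\Gamma_2$ be a product of countable groups. The following are equivalent.
\begin{enumerate}
\item There is a nontrivial $G$-boundary on which both $\Gamma_1$ and $\Gamma_2$ act minimally.
\item Each $\Gamma_i$ has a nontrivial $C^*$-simple quotient.
\end{enumerate}
Every boundary $X$ as in (1) is disjoint from $\partial_F\Gamma_1\times\partial_F\Gamma_2$, and every fiber of $\partial_FG\to\partial_F\Gamma_1\times\partial_F\Gamma_2$ maps onto $X$. If $\Gamma_1$ and $\Gamma_2$ are nontrivial and $C^*$-simple, then $X$ can be chosen free, metrizable and prime.
\end{thm}

The hypothesis on the group in Theorem~\ref{thm:main} is sharp.

\begin{thm}\label{thm:converse}
For a nontrivial countable group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is $C^*$-simple.
\item For every separable $G$-simple unital $C^*$-algebra $\cA$, there is a faithful $G$-boundary $X$ such that $\cA\otimes_{\min}C(X)$ is $G$-simple and all invariant intermediate $C^*$-algebras split.
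\item Every metrizable minimal $G$-space is disjoint from some faithful $G$-boundary.
\end{enumerate}
\end{thm}

Our construction descends from the use of strongly irreducible subshifts by Frisch, Tamuz and Vahidi Ferdowsi \cite{FTV}. With such subshifts, Glasner, Tsankov, Weiss and Zucker \cite{GTWZ} built continuum many mutually disjoint minimal flows, which can be taken proximal for icc groups. Flows on which prescribed subgroups act minimally were built by Frisch, Seward and Zucker \cite{FSZ} for normal subgroups, and by Bernshteyn and Frisch \cite{BF} in general. The condition on pairs of points that gives the splitting is a relative form of double minimality, which was studied for $\mathbb Z$ by King \cite{King} and Weiss \cite{Weiss}.

Two ingredients have to be added to these ideas. First, we make strong proximality compatible with gluing patterns (Lemma~\ref{lem:dense}). Second, we force any two configurations that differ at a single site to display a prescribed pair of patterns at a common position (Proposition~\ref{prop:pairs}). For this, nonamenability lets us store a copy of the whole configuration on a sparse set, and the icc property makes the storage locations recognizable.

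\subsection*{Organization of the paper}
Section~\ref{sec:prelim} reduces the splitting to a dynamical condition. Section~\ref{sec:schemes} introduces the symbolic systems we work with, and Section~\ref{sec:markers} builds the particular ones we need. Theorem~\ref{thm:main} and Corollary~\ref{cor:prime} are proved in Section~\ref{sec:ift}. Section~\ref{sec:necessity} contains the proof of Theorem~\ref{thm:converse}, and Section~\ref{sec:products} that of Theorem~\ref{thm:product}.

\section{Preliminaries and Notation}\label{sec:prelim}

Groups are countable and discrete, and $C^*$-algebras are unital. A $G$-space is a nonempty compact Hausdorff space with an action of $G$. Two minimal $G$-spaces are \emph{disjoint} if their product is minimal. We identify $\cA\otimes_{\min}C(X)$ with $C(X,\cA)$, so that $\cA$ consists of the constant functions. The primitive ideal space $\Prim\cA$ is quasi-compact, and it is second countable when $\cA$ is separable. The algebra $\cA$ is $G$-simple exactly when every orbit in $\Prim\cA$ is dense.

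Fix a proper length function $|\cdot|:G\to\mathbb N$ and the right invariant metric $d(g,h)=|gh^{-1}|$. Put $B_r=\{g:|g|\le r\}$, so that $B_rA$ is the $r$-neighborhood of $A\subset G$. A set is \emph{$\rho$-separated} if its distinct points are at distance greater than $\rho$. The group acts on $\Lambda^G$ by $(gx)(h)=x(hg)$. Subsets of $G$ are identified with points of $\{0,1\}^G$.

\subsection{Boundaries and $C^*$-simple groups}
A $G$-space $X$ is a \emph{boundary} if the orbit closure of each $\nu\in\Prob(X)$ contains all Dirac measures. Every boundary is the image of the Furstenberg boundary $\partial_FG$ under a unique $G$-map, and a product of boundaries is a boundary as soon as it is minimal.

A group $G$ is $C^*$-simple if and only if it acts freely on $\partial_FG$ \cite{KK,BKKO}. A \emph{uniformly recurrent subgroup} (URS) is a minimal closed conjugation invariant set of subgroups. By \cite{Ken}, $G$ is $C^*$-simple if and only if $\{\{e\}\}$ is its only URS consisting of amenable subgroups. A nontrivial $C^*$-simple group is nonamenable and icc.

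\subsection{A criterion for splitting}
Let $\cA$ be a $G$-$C^*$-algebra and let $X=\prod_{t\in\bT}X_t$ be a product of $G$-spaces. Consider the following condition.
\begin{itemize}
\item[$(*)$] Let $t\in\bT$, let $x,x'\in X$ satisfy $x_t\ne x'_t$, and let $J\in\Prim\cA$. Then the closure of $G(x,x',J)\cup G(x',x,J)$ in $X\times X\times\Prim\cA$ contains every $(z,z',J')$ with $z_s=z'_s$ for all $s\ne t$.
\end{itemize}
The last step of the next proof is the usual Stone--Weierstrass argument for operator fields (cf.\ \cite{Fell}).

\begin{proposition}\label{prop:criterion}
Suppose that each $X_t$ is totally disconnected and that $(*)$ holds. Then every $G$-invariant $C^*$-algebra $\cA\subset\cC\subset C(X,\cA)$ equals $C(X_T,\cA)$ for some $T\subset\bT$.
\end{proposition}
\begin{proof}
Put
\[R=\{(x,x',J):c(x)-c(x')\in J\text{ for all }c\in\cC\}.\]
This set is $G$-invariant and symmetric in $x,x'$. It is closed, since each $c$ is norm continuous and $J\mapsto\|a+J\|$ is lower semicontinuous for each $a\in\cA$. Let $T$ be the set of those $t$ such that $x_t=x'_t$ for all $(x,x',J)\in R$.

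Let $t\notin T$. By $(*)$, if $z$ and $z'$ agree off $t$, then $c(z)-c(z')$ lies in every primitive ideal, and so vanishes. Hence no $c\in\cC$ depends on the coordinate $t$. By continuity, $\cC\subset C(X_T,\cA)$.

Let $x\ne x'$ in $X_T$. Since $\cA\subset\cC$, the set $\{c(x):c\in\cC,\ c(x')=0\}$ is an ideal of $\cA$ containing $c(x)-c(x')$ for every $c\in\cC$. By the definition of $T$, it lies in no maximal ideal. So some $c\in\cC$ has $c(x)=1$ and $c(x')=0$. Applying a suitable continuous function to $c^*c$, we may assume that $c=1$ near $x$ and $c=0$ near $x'$.

Now let $U\subset X_T$ be clopen. For $x\in U$, compactness gives a finite product $c_x$ of such elements which is $1$ near $x$ and $0$ off $U$. By compactness again, $1_U=1-\prod_i(1-c_{x_i})$ for finitely many $x_i\in U$. Thus $\cC$ contains both $C(X_T)$ and $\cA$.
\end{proof}

\subsection{Separated sets}
We use the separated covering property from \cite[Theorem~1.1 and Section~2]{GTWZ}. It says that if $G$ is infinite, $U$ is a nonempty open subset of a minimal $G$-space $Y$, and $\rho\ge1$, then $Q^{-1}U=Y$ for some finite $\rho$-separated set $Q$. We need a non-Hausdorff version.

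\begin{lemma}\label{lem:scp}
Let $G$ be infinite, let $\cA$ be $G$-simple, and let $O\subset\Prim\cA$ be nonempty and open. For every $\rho$, there is a finite $\rho$-separated set $Q$ with $Q^{-1}O=\Prim\cA$.
\end{lemma}
\begin{proof}
Finitely many translates of any nonempty open set cover $\Prim\cA$. Therefore the Stone space of the Boolean algebra of regular open subsets of $\Prim\cA$ is a minimal $G$-space. Apply the separated covering property to the clopen set given by the interior of $\overline O$. We get a finite $\rho$-separated set $Q_0$ such that $O_1=Q_0^{-1}O$ is dense in $\Prim\cA$.

Choose $n$ with $Q_0\subset B_n$, and a maximal $(\rho+2n)$-separated set $L$. Then $Q_0L$ is $\rho$-separated. The set $O_2=\bigcap_{k\in B_{\rho+2n}}k^{-1}O_1$ is open and dense. So for each $J\in\Prim\cA$ there is $g$ with $gJ\in O_2$. By maximality, $L$ contains some $l\in B_{\rho+2n}g$, and then $lJ\in O_1$. Hence $(Q_0L)^{-1}O=\Prim\cA$, and a finite subset of $Q_0L$ suffices.
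\end{proof}

The next lemma uses the icc property in the spirit of \cite{FTV}.

\begin{lemma}\label{lem:sidon}
Let $G$ be an infinite icc group and let $\rho\ge1$. There is an infinite $\rho$-separated set $\Sigma$ such that
\[|\{f\in\Sigma:f\gamma\in B_\rho\Sigma\}|\le|B_\rho|+1\qquad\text{for every }\gamma\ne e.\]
\end{lemma}
\begin{proof}
We choose $f_1,f_2,\dots$ inductively, so that $f_n\notin B_\rho f_j$ for $j<n$ and the finite sets
\[N_n=\{f_i^{-1}bf_j:b\in B_\rho,\ \max(i,j)=n\}\setminus\{e\}\]
are pairwise disjoint. These requirements exclude finitely many values of $f_n$, together with finitely many cosets of centralizers of elements $b\ne e$. By B.~H.~Neumann's lemma, $G$ is not a finite union of cosets of subgroups of infinite index. So $f_n$ exists.

Let $\Sigma=\{f_1,f_2,\dots\}$ and $\gamma\ne e$. If $f_i\gamma\in B_\rho f_j$, then $\max(i,j)$ is the unique $n$ with $\gamma\in N_n$. Hence $f_i=f_n$ or $f_i\in B_\rho f_n\gamma^{-1}$.
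\end{proof}

\section{Gluing Schemes}\label{sec:schemes}

In this section $G$ is any infinite group. We work with a weak form of strong irreducibility, in which only certain finite patterns are required to glue.

Let $\Lambda$ be a finite alphabet with a \emph{blank} symbol $*$ and a subset $\Lambda^f\subset\Lambda\setminus\{*\}$ of \emph{final} symbols. For $z\in\Lambda^G$, put
\[\supp z=\{g:z(g)\ne*\},\qquad\dom z=\{g:z(g)\in\Lambda^f\}.\]

\begin{definition}\label{def:scheme}
A \emph{scheme} $\cZ$ is a $G$-invariant set of finitely supported elements of $\Lambda^G$, called \emph{blocks}, which contains the blank configuration and satisfies the following for some $r\ge1$.
\begin{itemize}
\item \emph{Locality.} A finitely supported configuration that agrees with some block on each ball $B_rg$ is a block.
\item \emph{Filling.} For every block $z$ and every finite $\Omega\supset B_r\supp z$, there is a block $z'$ with $z'=z$ on $\dom z$, $\Omega\subset\dom z'$, and $\supp z'\subset B_r\Omega$.
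\end{itemize}
We call $r$ a \emph{range}, and say that $z'$ is obtained by \emph{filling $z$ on $\Omega$}. We denote by $X(\cZ)$ the subshift of all $x\in(\Lambda^f)^G$ that agree with some block on each finite set.
\end{definition}

Any number larger than a range is a range. By filling repeatedly, we see that each block $z$ agrees on $\dom z$ with a point of $X(\cZ)$. In particular, $X(\cZ)\ne\emptyset$.

A \emph{refinement} of $\cZ$ is a scheme $\cZ'$ with a map between the final alphabets that sends $X(\cZ')$ into $X(\cZ)$. We say that points in the image \emph{come from} $\cZ'$. The product $\cY\times\cZ$ of two schemes, in which a pair of symbols is final when both entries are, is a scheme refining each of them.

For a block $a$ and $p\in G$, define the translate $a^p$ by $a^p(gp)=a(g)$. We say that $x$ \emph{shows $a$ at $p$} if $x=a^p$ on $(\dom a)p$. By locality, the union of finitely many blocks whose supports are at mutual distance greater than $2r$ is a block. So $a^Q=\bigcup_{q\in Q}a^q$ is a block whenever $Q$ is finite and sufficiently separated. If $x$ shows $a^Q$ at $p$, then it shows $a$ at $qp$ for all $q\in Q$.

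The next proposition lets one scheme dictate where patterns appear in another. A \emph{$\rho$-marking} on a scheme $\cY$ is a continuous equivariant map
\[X(\cY)\to(\{-,0,1\}\sqcup S)^G,\qquad y\mapsto\kappa_y,\]
where $S\subset G$ is finite, such that the set of \emph{markers} $\{p:\kappa_y(p)\ne-\}$ is always $\rho$-separated. We call $\kappa_y(p)$ the \emph{instruction} at $p$, and put $C(y)=\{p:\kappa_y(p)\in S\}$. The instruction $s\in S$ at $p$ will mean ``copy a bit from the site $s^{-1}p$''.

\begin{proposition}\label{prop:stamp}
Let $\cZ$ be a scheme with blocks $a_0,a_1$, and let $\beta:\Lambda^f\to\{0,1\}$. There are $\rho\ge1$, a finite set $\Delta\supset\dom a_0\cup\dom a_1$, and maps $u_i:\Delta\to\Lambda^f$ extending $a_i|_{\dom a_i}$, with the following property.

For every scheme $\cY$ with a $\rho$-marking, there is a refinement $\cZ'$ of $\cY\times\cZ$ such that, for each $(y,x)$ coming from $\cZ'$ and each marker $p$ of $y$, there is $i(p)\in\{0,1\}$ satisfying:
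\begin{enumerate}
\item $x(gp)=u_{i(p)}(g)$ for all $g\in\Delta$;
\item $i(p)=\kappa_y(p)$ if $\kappa_y(p)\in\{0,1\}$;
\item $i(p)=\beta(x(s^{-1}p))$ if $\kappa_y(p)=s\in S$ and $s^{-1}p\notin\Delta C(y)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: two interchangeable blocks.} Let $r$ be a range of $\cZ$. Choose $m$ with $\supp a_0\cup\supp a_1\subset B_m$, and put
\[n=m+3r,\qquad N=n+5r,\qquad\rho=2N+4r,\qquad\Delta=B_n.\]
Fill the blank block on $B_{n+2r}\setminus B_n$ to get a block $w$. Its support is at distance greater than $2r$ from $B_m$, so $a_i\cup w$ is a block. Fill $a_i\cup w$ on $B_{n+4r}$ to get a block $z_i$ supported in $B_N$. Then $z_0=z_1$ on $B_{n+2r}\setminus B_n$. Put $u_i=z_i|_\Delta$.

Say that a block $z$ \emph{has stamp $i$ at $p$} if $z=z_i^p$ on $B_{n+2r}p$. Stamps persist under filling. Moreover, a stamp can be \emph{switched}: replacing $z$ by $z_{1-i}^p$ on $\Delta p$ gives a block with the same domain and support. This follows from locality, since a ball of radius $r$ meeting $\Delta p$ lies in $B_{n+2r}p$.

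\emph{Step 2: the new blocks.} Choose $\ell$ such that $S\subset B_\ell$ and $\kappa_y(p)$ depends only on $y|_{B_\ell p}$. For a block $y$ of $\cY$, the value $\kappa_y(p)$ is then defined whenever $B_\ell p\subset\dom y$. It is unchanged by filling, and the resulting markers are $\rho$-separated.

Put $R=\ell+N+2r$. A block of $\cZ'$ is a triple $(y,z,A)$, consisting of a block of $\cY$, a block of $\cZ$ and a finite set, such that:
\begin{itemize}
\item[(B1)] $B_RA\subset\dom z$ and $B_R\supp z\subset\dom y$.
\item[(B2)] $z$ has a stamp at each marker $p\in B_{N+2r}\supp z$. It has stamp $\kappa_y(p)$ there if $\kappa_y(p)\in\{0,1\}$.
\item[(B3)] If $p\in B_nA$, $\kappa_y(p)=s\in S$ and $s^{-1}p\notin\Delta C(y)$, then $z$ has stamp $\beta(z(s^{-1}p))$ at $p$.
\end{itemize}
By (B1), all instructions and symbols needed to read (B2) and (B3) are defined. The symbol of the triple at $g$ is $(y(g),z(g),1_A(g))$. It is final when the first two entries are final and the third is $1$. Thus the triple has domain $A$ and support $\supp y$.

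Each instance of (B1)--(B3) involves only a ball of bounded radius, so locality holds. Conclusions (1)--(3) follow from (B2) and (B3). It remains to check filling.

\emph{Step 3: filling.} Let $\Omega$ be a finite set containing the $r'$-neighborhood of $\supp y$, where $r'$ is a range for both $\cY$ and $\cZ$. Put $\Omega_1=B_R\Omega$. Fill $y$ on $B_{R+2N+5r}\Omega_1$ to get $y'$. Let $L$ be the set of markers of $y'$ in
\[B_{N+3r}\Omega_1\setminus B_{N+2r}\supp z.\]
For each $p\in L$, add the block $z_i^p$ to $z$, where $i=\kappa_{y'}(p)$ if this is $0$ or $1$, and $i=0$ otherwise. All the supports involved are at mutual distance greater than $2r$, so the union is a block. Fill it on $\Omega_1\cup B_{N+r}L$ to get $z''$. Then
\[\Omega_1\subset\dom z'',\qquad\supp z''\subset B_r\Omega_1\cup B_{N+2r}L\subset B_{2N+5r}\Omega_1.\]
So $(y',z'',\Omega)$ satisfies (B1). A marker in $B_{N+2r}\supp z''$ either lies in $B_{N+3r}\Omega_1$, or lies in $B_\rho L$ and hence in $L$. In both cases it belongs to $L\cup B_{N+2r}\supp z$. So (B2) holds too.

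Finally, switch the stamp at every $p$ where (B3) fails for $(y',z'',\Omega)$, and call the result $z'$. Distinct stamps occupy disjoint sets. Only symbols in $\Delta C(y')$ change, so the bits $\beta(z''(s^{-1}p))$ in (B3) are unaffected. Hence $(y',z',\Omega)$ is a block of $\cZ'$. No switch occurs at a point of $B_nA$, since (B3) already held there. Thus the new triple agrees with the old one on $A$. Its support lies within a fixed distance of $\Omega$, so filling holds for a sufficiently large range.
\end{proof}

We often use the following special case. Let $a$ be a block of $\cZ$, and let $y\mapsto M(y)\subset G$ be a continuous equivariant map on $X(\cY)$ whose values are sufficiently separated. Then $\cZ$ has a refinement such that every point coming from it shows $a$ at all points of $M(y)$, for some $y\in X(\cY)$. We call this \emph{stamping $a$ along $M$}.

\section{Construction of Markers}\label{sec:markers}

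\subsection{Markers from a free boundary}
The first lemma will produce strong proximality. Its proof begins with a standard Hahn--Banach reformulation of that property (cf.\ \cite{KRS}).

\begin{lemma}\label{lem:dense}
Let $G$ be nontrivial and $C^*$-simple, and let $\rho\ge1$ and $0<\varepsilon<1$. There are a probability measure $\mu$ on $G$ with finite $\rho$-separated support, a scheme $\cY$, and a continuous equivariant map $y\mapsto M(y)$ from $X(\cY)$ to the $\rho$-separated sets, such that
\[\mu(\{s:sg\in M(y)\})\ge1-\varepsilon\qquad(y\in X(\cY),\ g\in G).\]
\end{lemma}
\begin{proof}
By freeness, there is a nonempty open set $U\subset\partial_FG$ with $\gamma U\cap U=\emptyset$ for all $\gamma\in B_\rho\setminus\{e\}$. Take a continuous function $0\le f\le1_U$ with maximum $1$. Every probability measure $\nu$ on $\partial_FG$ satisfies $\sup_s\nu(f\circ s)=1$. By the Hahn--Banach theorem, there is therefore a finitely supported probability measure $\mu_0$ with $\sum_s\mu_0(s)f\circ s>1-\varepsilon/4$ everywhere.

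Fix $b\in\partial_FG$ and put $P=\{g:gb\in U\}$. This set is $\rho$-separated, and $\mu_0(\{s:sg\notin P\})<\varepsilon/4$ for all $g$. In particular, $\mu_0(P)>1/2$. Let $\mu$ be $\mu_0$ conditioned on $P$. Then every right translate $P'$ of $P$ satisfies
\begin{equation}\label{eq:dense}
\mu(\{s:sg\notin P'\})\le\varepsilon/2\qquad(g\in G).
\end{equation}

Put $W=B_\rho\supp\mu$. We use the alphabet $\{*,0,1\}$, with $0$ and $1$ final. Call a finitely supported $z$ a block if, for each $g$, there are right translates $P',P''$ of $P$ such that
\[z(h)\in\{1_{P'}(h),1_{P''}(h)\}\qquad(h\in Wg\cap\dom z),\]
and such that $P'=P''$ if $Wg\not\subset\dom z$. This condition is local.

To fill $z$ on $\Omega\supset WW^{-1}\dom z$, extend it by $1_P$ on $\Omega\setminus\dom z$. The condition is clear for sets $Wg$ that are contained in $\dom z$ or disjoint from it. Any other $Wg$ lies in $\Omega$. On it, $z$ used a single translate, and we have added one more. So we have a scheme $\cY$.

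Let $M(y)$ be the set of $p$ such that $y(p)=1$ and $y=0$ on $B_\rho p\setminus\{p\}$. It is $\rho$-separated. Given $y$ and $g$, take $P',P''$ as above. If $s\in\supp\mu$ and $sg\in P'\cap P''$, then $sg\in M(y)$, because both sets are $\rho$-separated. Now apply \eqref{eq:dense}.
\end{proof}

\subsection{Markers along an infinite set}
We use the Lov\'asz Local Lemma \cite{AS} in the following form. Suppose that each of finitely many events has probability at most $q$ and is mutually independent of all but at most $k-1$ of the others. If $3qk\le1$, then with positive probability none of them occurs. The next lemma is a version, for schemes, of an argument of Bernshteyn--Frisch \cite{BF}. The use of conditional probabilities follows \cite{BW}.

\begin{lemma}\label{lem:syndetic}
Let $\Sigma\subset G$ be infinite and let $\rho,m\ge1$. There are a finite set $F\subset\Sigma$, a scheme $\cY$, and a continuous equivariant map $y\mapsto M(y)$ from $X(\cY)$ to the $\rho$-separated sets, such that $|M(y)\cap Fg|\ge m$ for all $y\in X(\cY)$ and $g\in G$.
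\end{lemma}
\begin{proof}
For $y\in\{0,1\}^G$, define $M(y)$ as in the previous proof. Take a $2\rho$-separated set $F\subset\Sigma$ of size $N\ge m$, and put $W=B_\rho F$. Choose $y$ uniformly at random. The event $\mathcal E_g=\{|M(y)\cap Fg|<m\}$ depends only on $y|_{Wg}$. The events $fg\in M(y)$, for $f\in F$, are independent and have probability $\theta=2^{-|B_\rho|}$. Hence
\[\mathbb P(\mathcal E_g)\le mN^m(1-\theta)^{N-m}=:q^2.\]
Fix $N$ so large that $3q|W|^2\le1$.

Use the alphabet $\{*,0,1\}$ as before. Call a finitely supported $z$ a block if $\mathbb P(\mathcal E_g\mid z)\le q$ for all $g$, where we condition on $y=z$ on $\dom z$. This condition is local and holds for the blank configuration. If $Wg\subset\dom z$, it forces $\mathcal E_g$ to fail. So it remains to check filling.

Let $\Omega\supset WW^{-1}\dom z$ be finite. Extend $z$ to $z'$ by independent fair bits on $\Omega\setminus\dom z$. For each $g$ such that $Wg$ meets $\Omega\setminus\dom z$, consider the event $\mathbb P(\mathcal E_g\mid z')>q$. If $Wg$ meets $\dom z$, then $Wg\subset\Omega$, and this event has probability $\mathbb P(\mathcal E_g\mid z)\le q$. Otherwise, it has probability at most $q^2/q=q$ by Markov's inequality. Each $Wg$ meets at most $|W|^2$ of the sets $Wg'$. The Local Lemma gives a choice of $z'$ that is a block.
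\end{proof}

\subsection{Markers that detect differences}
Next we assign to every site a storage location of its own, far from all the other locations. The polynomial bound is essential for what follows.

\begin{lemma}\label{lem:pointers}
Let $G$ be nonamenable. There is $c>0$ with the following property. For every finite symmetric set $E\ni e$, there are $S\subset G$ with $|S|\le(2|E|)^c$ and a scheme $\cY$ with final alphabet $S$, such that for all $y\in X(\cY)$ the map $\tau_y(g)=y(g)g$ satisfies
\[\tau_y(g')\notin E\tau_y(g)\qquad(g\ne g').\]
\end{lemma}
\begin{proof}
By nonamenability, there is a finite set $S_0$ with $|S_0A|\ge2|A|$ for all finite $A$. Choose $h\notin EE$. Put $K=\{e,h,h^{-1}\}$ and $E_1=KEKEK$, so that $|E_1|\le27|E|^2$. Let $P$ be a maximal set with $p'\notin E_1p$ for distinct $p,p'\in P$. Then $G=E_1P$.

Let $n$ be least with $2^n\ge|E_1|$, and put $S_1=E_1S_0^n$. For finite $A$ we have $S_0^nA\subset E_1(P\cap S_1A)$, and so $|P\cap S_1A|\ge|A|$. Hall's marriage theorem gives an injection $\sigma:G\to P$ with $\sigma(g)\in S_1g$. Put $S=S_1\cup hS_1$. Then $|S|\le2|E_1||S_0|^n\le(2|E|)^c$, where $c$ depends only on $|S_0|$.

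For finitely supported $z:G\to S\sqcup\{*\}$, put $\tau_z(g)=z(g)g$ on $\dom z$, and $N(z)=E\tau_z(\dom z)$. Call $z$ a block if:
\begin{itemize}
\item[(P1)] $\tau_z(g')\notin E\tau_z(g)$ for distinct $g,g'\in\dom z$;
\item[(P2)] $\{q,hq\}\not\subset N(z)$ whenever $g\notin\dom z$ and $q\in S_1g$.
\end{itemize}
These conditions are local. Let $\Omega\supset S^{-1}ES\dom z$ be finite. For $g\in\Omega\setminus\dom z$, use (P2) to choose
\[\tau_{z'}(g)\in\{\sigma(g),h\sigma(g)\}\setminus N(z).\]
This defines an extension $z'$ of $z$ to $\Omega$. It satisfies (P1), because $KEK\subset E_1$.

To check (P2), let $g\notin\Omega$ and $q\in S_1g$. By the choice of $\Omega$, neither $q$ nor $hq$ lies in $N(z)$. Suppose that $q\in E\tau_{z'}(g_1)$ and $hq\in E\tau_{z'}(g_2)$, with $g_1,g_2\in\Omega\setminus\dom z$. Then $\sigma(g_2)\in E_1\sigma(g_1)$, so $g_1=g_2$. But then $h\in EE$, a contradiction.
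\end{proof}

We can now prove the main step toward $(*)$.

\begin{proposition}\label{prop:pairs}
Let $G$ be a nonamenable icc group. Let $\cZ$ be a scheme with blocks $a_0,a_1$, and let $\beta:\Lambda^f\to\{0,1\}$. There is a refinement $\cZ'$ of $\cZ$ with the following property. If $x,x'$ come from $\cZ'$ and $\beta(x(e))\ne\beta(x'(e))$, then there is $p\in G$ at which one of $x,x'$ shows $a_0$ and the other shows $a_1$.
\end{proposition}
\begin{proof}
Take $\rho,\Delta,u_0,u_1$ from Proposition~\ref{prop:stamp}, and put $D=B_\rho$. Take $\Sigma$ from Lemma~\ref{lem:sidon}. Apply Lemma~\ref{lem:syndetic} with $m=|D|+2$ to get $F\subset\Sigma$, a scheme $\cY_1$ and a map $M$.

For $k\ge1$, choose distinct $v_0,\dots,v_k\in\Sigma\setminus F$, and put
\[I=F\cup\{v_0,\dots,v_k\},\qquad E=I^{-1}DFF^{-1}DI.\]
The sets $F$ and $D$ do not depend on $k$, so $|E|=O(k^2)$. Fix $k$ with $(2|E|)^c\le2^k$. Lemma~\ref{lem:pointers} gives a set $S$ and a scheme $\cY_2$, and we can fix an injection $(\phi_1,\dots,\phi_k):S\to\{0,1\}^k$.

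We define a marking on $\cY=\cY_1\times\cY_2$. For $y=(y_1,y_2)$, write $\tau=\tau_{y_2}$, and call the points of $\tau(G)$ \emph{centers}. If $s=y_2(g)$ and $p=sg=\tau(g)$, set
\[\kappa_y(fp)=0\ \ (f\in F),\qquad\kappa_y(v_jp)=\phi_j(s)\ \ (1\le j\le k),\qquad\kappa_y(v_0p)=v_0s.\]
The last of these is the instruction to copy from $g$. Set $\kappa_y=1$ on $M(y_1)\setminus DI\tau(G)$, and $\kappa_y=-$ elsewhere. Since $I$ is $\rho$-separated and $I^{-1}DI\subset E$, this is a well defined $\rho$-marking, with copy instructions in $v_0S$.

\emph{Claim.} If $h$ is not a center, then $\kappa_y(fh)=1$ for some $f\in F$.

If $Fh$ meets both $DIp$ and $DIp'$ for centers $p,p'$, then $p'\in Ep$, and so $p'=p$. Thus $Fh$ meets $DIp$ for at most one center $p$. For that center, $hp^{-1}\ne e$, so Lemma~\ref{lem:sidon} gives $|Fh\cap DIp|\le|D|+1$. Since $|Fh\cap M(y_1)|\ge|D|+2$, the claim follows.

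Let $\cZ'$ be given by Proposition~\ref{prop:stamp}, and let $(y,x)$ and $(y',x')$ come from it. Suppose that there is no point at which one of $x,x'$ shows $a_0$ and the other shows $a_1$. Then the indices $i(q)$ and $i'(q)$ agree at every common marker $q$.

If $p$ were a center for $y$ but not for $y'$, the claim would give $f\in F$ with $i(fp)=0$ and $i'(fp)=1$. By symmetry, $y$ and $y'$ have the same centers. Let $p=sg=s'g'$ be a center, where $s=y_2(g)$ and $s'=y_2'(g')$. Comparing indices at $v_1p,\dots,v_kp$ gives $s=s'$, and hence $g=g'$. Therefore $y_2=y_2'$. In particular, $C(y)=C(y')$.

If $e=gq$ with $g\in\Delta$ and $q\in C(y)$, then $x(e)=u_{i(q)}(g)=x'(e)$. Otherwise, at $q=v_0\tau(e)$ we have $\beta(x(e))=i(q)=i'(q)=\beta(x'(e))$. In both cases $\beta(x(e))=\beta(x'(e))$, as required.
\end{proof}

\subsection{Freeness and amenability}

\begin{lemma}\label{lem:extra}
\
\begin{enumerate}
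\item For each $\gamma\ne e$, there is a scheme $\cY$ such that $\gamma$ has no fixed point in $X(\cY)$.
\item Let $G$ be exact and let $n,N\ge1$. There are a scheme $\cY$ and a continuous map $\eta:X(\cY)\to\Prob(G)$ such that $\|\eta(ky)-k\eta(y)\|_1\le16/N$ for all $y$ and all $k\in B_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take as blocks the finite partial proper $3$-colorings of the graph with edges $\{g,\gamma g\}$. They can be filled greedily.

(2) Put $\delta=1/N$ and $K=B_n$. Exact groups have property A \cite{Oza}. So there are $R,L\in\mathbb N$ and probability measures $m_g$ on $B_Rg$, with values in $\frac1L\mathbb Z$, such that $\|m_g-m_{kg}\|_1\le\delta$ for all $g\in G$ and $k\in K$.

A block consists of a finite set $A$ and functions $f_g:B_Rg\to\frac\delta L\mathbb Z\cap[0,2]$, all but finitely many of them zero, such that:
\begin{itemize}
\item for $k\in K$, the norm $\|f_g-f_{kg}\|_1$ is at most $4\delta$, and is at most $2\delta$ unless $g,kg\in A$;
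\item $\|f_g\|_1\ge1/2$ on $A$, $\|f_g\|_1\le1$ off $A$, and $\|f_g\|_1=1$ on $KA\setminus A$.
\end{itemize}
The symbol at $g$ records $1_A(g)$ and the function $h\mapsto f_g(hg)$. It is final when $g\in A$. The conditions are local.

Let $d_K$ be the (possibly infinite) path metric for the edges $\{g,kg\}$, $k\in K$. To fill on a set $\Omega$ containing the $(N+1)$-neighborhood of the support for $d_K$, replace $A$ by $\Omega$ and $f_g$ by $f_g+\chi(g)m_g$, where
\[\chi(g)=\min\{1,\ \delta d_K(g,A),\ (1+\delta-\delta d_K(g,\Omega))_+\}.\]
The added term vanishes on $A$ and changes by at most $2\delta$ along each edge. It has norm $1$ on $K\Omega\setminus\Omega$. If $g\in\Omega\setminus A$ and $j=d_K(g,A)$, then the new norm at $g$ is at least $(1-2\delta j)_++\min\{1,\delta j\}\ge1/2$. So the result is a block.

Finally, put $\eta(y)(h)=f_e(h^{-1})/\|f_e\|_1$. The quantity to be estimated is the distance between the normalizations of $f_e$ and $f_k$, which is at most $16\delta$.
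\end{proof}

\section{Intermediate Subalgebras and the Factor theorem}\label{sec:ift}

In this section, $G$ and $\cA$ are as in Theorem~\ref{thm:main}. We first show that several schemes can be refined separately so as to satisfy joint requirements.

\begin{proposition}\label{prop:joint}
Let $\cZ_1,\dots,\cZ_k$ be schemes with blocks $a_1,\dots,a_k$. Each of the following can be achieved by passing to refinements $\cZ_j'$. Here $x_j$ and $x'_j$ denote arbitrary points coming from $\cZ_j'$.
\begin{enumerate}
\item[(a)] Let $\varepsilon>0$. There is a finitely supported probability measure $\mu$, independent of the $x_j$, with
\[\mu(\{s:x_j\text{ shows }a_j\text{ at }s\text{ for all }j\})\ge1-\varepsilon.\]
\item[(b)] Let $H\le G$ be infinite. For all $x_1,\dots,x_k$, there is $h\in H$ such that every $x_j$ shows $a_j$ at $h$.
\item[(c)] Let $a_1'$ be another block of $\cZ_1$, let $\beta$ be a $\{0,1\}$-valued map on the final alphabet of $\cZ_1$, and let $O\subset\Prim\cA$ be nonempty and open. Whenever $\beta(x_1(e))\ne\beta(x_1'(e))$ and $J\in\Prim\cA$, there is $g\in G$ such that:
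\begin{itemize}
\item $gJ\in O$;
\item one of $x_1,x_1'$ shows $a_1$ at $g$, and the other shows $a_1'$ at $g$;
\item both $x_j$ and $x_j'$ show $a_j$ at $g$, for every $j\ge2$.
\end{itemize}
\end{enumerate}
\end{proposition}
\begin{proof}
(a) We may assume that $\varepsilon<1$. Apply Lemma~\ref{lem:dense} with error $\varepsilon/k$ and with $\rho$ large. Stamp each $a_j$ along the resulting map $M$.

(b) We use induction on $k$. Choose an infinite set $\Sigma\subset H$ so separated that $a_j^Q$ is a block for all $j$ and all finite $Q\subset\Sigma$. By Lemma~\ref{lem:syndetic} and stamping, there are a finite set $F\subset\Sigma$ and a refinement of $\cZ_1$ such that $x_1$ shows $a_1$ at some point of $Fg$, for every $g$. This settles the case $k=1$.

If $k>1$, apply the induction hypothesis to the blocks $a_2^F,\dots,a_k^F$. We obtain $h\in H$ at which $x_j$ shows $a_j^F$ for all $j\ge2$. Choose $f\in F$ such that $x_1$ shows $a_1$ at $fh$. Then $fh\in H$ is as required.

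(c) By Lemma~\ref{lem:scp}, there is a finite set $Q$ with $Q^{-1}O=\Prim\cA$, so separated that $b_j=a_j^Q$ and $b_1'=(a_1')^Q$ are blocks. Apply Lemma~\ref{lem:dense} with error $1/(2k)$ and with $\rho$ large, and put $S=\supp\mu$. For $j\ge2$, refine $\cZ_j$ by stamping $b_j$ along $M$. Since $S$ is $\rho$-separated, $b_1^S$ and $(b_1')^S$ are blocks. Refine $\cZ_1$ by applying Proposition~\ref{prop:pairs} to these two blocks and $\beta$.

Now take points as in (c). There is $p$ at which one of $x_1,x_1'$ shows $b_1^S$ and the other shows $(b_1')^S$. Since $2(k-1)/(2k)<1$, there is $s\in S$ such that $x_j$ and $x_j'$ show $b_j$ at $sp$ for all $j\ge2$. Choose $q\in Q$ with $qspJ\in O$. Then $g=qsp$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Enumerate $G\setminus\{e\}$ as $(\gamma_n)$, the family $\mathcal H\cup\{G\}$ as $(H_n)$, and a base of nonempty open subsets of $\Prim\cA$ as $(O_n)$, allowing repetitions. We construct schemes $\cZ_\sigma$, indexed by finite binary words. For the empty word, take all finitely supported configurations over $\{*,0\}$, with $0$ final.

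Suppose that $\cZ_\sigma$ is defined for all words of length $n$. A \emph{task of stage $n$} consists of distinct words $\sigma_1,\dots,\sigma_k$ of length $n$, patterns $w_j$ on $B_n$ in the final alphabet of $\cZ_{\sigma_j}$, and one of the following:
\begin{enumerate}
\item[(a)] the number $\varepsilon=1/(n+2)$;
\item[(b)] a subgroup $H_i$ with $i\le n$;
\item[(c)] a second pattern $w_1'$ for $\cZ_{\sigma_1}$, a $\{0,1\}$-valued map $\beta$ on its final alphabet, and a set $O_i$ with $i\le n$.
\end{enumerate}
There are finitely many tasks. We treat them in turn, keeping a current refinement of each $\cZ_\sigma$. If some pattern of a task is not the restriction of a point coming from the relevant current refinement, we skip the task. Otherwise, we choose blocks of the current refinements whose domains contain $B_n$ and whose restrictions to $B_n$ map to the given patterns. We then refine by the corresponding part of Proposition~\ref{prop:joint}. The conclusions of that proposition survive all later refinements.

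After the last task, take the product of each current scheme with the scheme of Lemma~\ref{lem:extra}(1) for $\gamma_n$. If $G$ is exact, also take the product with the scheme of Lemma~\ref{lem:extra}(2), with both parameters equal to $n+1$. Let $\cZ_{\sigma0}$ and $\cZ_{\sigma1}$ both be the resulting refinement of $\cZ_\sigma$.

For $t\in\bT$, put
\[X_t=\varprojlim_nX(\cZ_{t|n}).\]
This is a nonempty, metrizable, totally disconnected $G$-space. By Lemma~\ref{lem:extra}, the action is free, and it is amenable if $G$ is exact.

Write $x^{(n)}$ for the image of $x\in X_t$ in $X(\cZ_{t|n})$. Take distinct $t_1,\dots,t_k$ and nonempty open sets $U_j\subset X_{t_j}$. For all large $n$, the words $t_j|n$ are distinct, and each $U_j$ contains a nonempty cylinder $\{x:x^{(n)}|_{B_n}=w_j\}$. A task whose patterns define nonempty cylinders was not skipped. If a point shows the block chosen for $w_j$ at $g$, then its translate by $g$ lies in $U_j$.

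The tasks of type (a) therefore give the following. For each nonempty open $U\subset X$ and each $\varepsilon>0$, there is $\mu$ with $\sum_s\mu(s)1_U(sx)\ge1-\varepsilon$ for all $x\in X$. Integrating against any $\nu\in\Prob(X)$, we find $s$ with $(s\nu)(U)\ge1-\varepsilon$. Hence $X$ is a boundary, and so are its factors $X_t$. The tasks of type (b) show that every $H_i$-orbit in $X$ is dense.

We next verify $(*)$. Let $x_t\ne x_t'$ and $J\in\Prim\cA$. After translating $(x,x',J)$, we may assume that $x_t^{(n)}(e)\ne(x'_t)^{(n)}(e)$ for some $n$, and hence for all large $n$. So for large $n$, some $\beta$ separates these two symbols. Let $t=t_1,t_2,\dots,t_k$ be distinct. Let $U_1,U_1'\subset X_t$, $U_j\subset X_{t_j}$ for $j\ge2$, and $O\subset\Prim\cA$ be nonempty open sets. A task of type (c) yields $g$ such that
\[gJ\in O,\qquad(gx_t,gx'_t)\in(U_1\times U_1')\cup(U_1'\times U_1),\]
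and $gx_{t_j},gx'_{t_j}\in U_j$ for $j\ge2$. This is $(*)$.

Assertion (2) now follows from Proposition~\ref{prop:criterion}. The set $T$ is unique because each $X_t$ has more than one point. For the same reason, $(*)$ shows that every orbit in $X\times\Prim\cA=\Prim C(X,\cA)$ is dense. So $C(X,\cA)$ is $G$-simple.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prime}]
Apply Theorem~\ref{thm:main} with $\cA=C(Y)$, and take one of the spaces $X_t$. Then $Y\times X_t$ is minimal, and no factor lies strictly between it and $Y$. Each factor $Z$ of $X_t$ gives the intermediate factor $Y\times Z$, so $X_t$ is prime.
\end{proof}

\begin{example}
Let $G$ be a nontrivial torsion-free $C^*$-simple group, and let $\mathcal H$ consist of its infinite cyclic subgroups. We obtain a prime $G$-boundary on which every nontrivial element acts as a minimal homeomorphism.
\end{example}

\begin{example}
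Let $G=\mathrm{PSL}_n(\mathbb Z)$ with $n\ge3$, and let $Y$ be the full flag manifold. We obtain a free, prime, amenable $G$-boundary that is disjoint from $Y$, and hence from all the boundaries appearing in Dani's theorem.
\end{example}

\section{On the Assumption of \texorpdfstring{$C^*$}{C*}-Simplicity}\label{sec:necessity}

As explained in \cite[Section~5]{AJ}, invariant ideals of the ambient tensor product are an obstruction to splitting. Amenable uniformly recurrent subgroups produce such ideals.

\begin{lemma}\label{lem:urs}
Let $X$ be a $G$-boundary and let $\cU$ be a URS of $G$ consisting of amenable subgroups. If $X\times\cU$ is minimal, then every $H\in\cU$ acts trivially on $X$.
\end{lemma}
\begin{proof}
The set of pairs $(\nu,H)\in\Prob(X)\times\cU$ such that $H$ fixes $\nu$ is closed and invariant. It is nonempty by amenability. Since $X$ is a boundary, it meets $X\times\cU$. By minimality, it contains $X\times\cU$.
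\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Theorem~\ref{thm:main} gives (1)$\Rightarrow$(2), and taking $\cA$ commutative gives (2)$\Rightarrow$(3). Assume (3). A URS $\cU$ of amenable subgroups is a metrizable minimal $G$-space, so it is disjoint from some faithful boundary. Lemma~\ref{lem:urs} gives $\cU=\{\{e\}\}$. Hence $G$ is $C^*$-simple by \cite{Ken}.
\end{proof}

\begin{remark}
The boundaries in Theorem~\ref{thm:main} must depend on $\cA$, since $X_t\times X_t$ is not minimal. Separability of $\cA$ cannot be dropped either, since no nontrivial boundary is disjoint from $\partial_FG$. We also stress that the theorem concerns invariant subalgebras of the tensor product. We do not classify the $C^*$-algebras between $C_r^*(G)$ and $C(X)\rtimes_rG$.
\end{remark}

\section{Boundaries of Product Groups}\label{sec:products}

Throughout this section, $G=\Gamma_1\times\Gamma_2$.

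\begin{proposition}\label{prop:disjoint}
Let $X$ be a $G$-space on which both $\Gamma_1$ and $\Gamma_2$ act minimally. Then $X$ is disjoint from $\partial_F\Gamma_1\times\partial_F\Gamma_2$.
\end{proposition}
\begin{proof}
Any two $\Gamma_1$-minimal subsets of $X\times\partial_F\Gamma_1$ project onto $X$. So they contain points $(x,b)$ and $(x,b')$ with the same first coordinate. These points are proximal, so the two sets meet and are equal. Let $M$ be the unique $\Gamma_1$-minimal subset.

The action of $\Gamma_2$ on the first coordinate commutes with $\Gamma_1$, so it preserves $M$. Since $\Gamma_2$ is minimal on $X$ and $M$ projects onto $\partial_F\Gamma_1$, we get $M=X\times\partial_F\Gamma_1$. A nonempty closed $G$-invariant subset of $X\times\partial_F\Gamma_1\times\partial_F\Gamma_2$ therefore contains $X\times\partial_F\Gamma_1\times\{b_2\}$ for some $b_2$. Applying $\Gamma_2$, we see that it is the whole space.
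\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Suppose that $\Gamma_1$ and $\Gamma_2$ are nontrivial and $C^*$-simple. Then $G$ is $C^*$-simple by \cite[Theorem~1.4]{BKKO}. Theorem~\ref{thm:main}, with $\cA=\mathbb C$ and $\mathcal H=\{\Gamma_1,\Gamma_2\}$, gives a free, metrizable, prime $G$-boundary on which both factors act minimally. This proves the last assertion. Applying it to quotients proves (2)$\Rightarrow$(1).

Conversely, let $X$ be as in (1). Replace each $\Gamma_i$ by its image in $\mathrm{Homeo}(X)$, which is nontrivial. Let $\cU$ be a URS of $\Gamma_1$ consisting of amenable subgroups. It is also a URS of $G$, on which $\Gamma_2$ acts trivially. Since $\Gamma_2$ is minimal on $X$, the $G$-space $X\times\cU$ is minimal. Lemma~\ref{lem:urs} and faithfulness give $\cU=\{\{e\}\}$. So $\Gamma_1$ is $C^*$-simple by \cite{Ken}. The same argument applies to $\Gamma_2$.

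Finally, let $X$ be any boundary as in (1), for the original groups. By Proposition~\ref{prop:disjoint}, $X\times\partial_F\Gamma_1\times\partial_F\Gamma_2$ is minimal, so it is a $G$-boundary. The canonical map therefore factors as
\[\partial_FG\twoheadrightarrow X\times\partial_F\Gamma_1\times\partial_F\Gamma_2\longrightarrow\partial_F\Gamma_1\times\partial_F\Gamma_2.\]
Hence each of its fibers maps onto $X$.
\end{proof}

\begin{remark}
Under the conditions of Theorem~\ref{thm:product}, the preimage in $\partial_FG$ of a point of $X$ is a proper closed set that maps onto $\partial_F\Gamma_1\times\partial_F\Gamma_2$. So the canonical map is not irreducible, and it is not the Gleason cover of the product. This applies already to $G=F_2\times F_2$. The restriction to products of boundaries in \cite[Theorem~1.1]{AJ} is therefore essential, even when the coefficient space is a point.
\end{remark}

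\end{document}
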